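\documentclass[a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\Hk}{H^{\mathrm{kdv}}}\newcommand{\Kc}{\mathcal K}
\newcommand{\Cc}{\mathcal C}\newcommand{\Uc}{\mathcal U}\newcommand{\Dc}{\mathcal D}
\newcommand{\Zc}{\mathcal Z}\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}
\newcommand{\ep}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\lm}{\lambda}
\newcommand{\lf}{\mathfrak l}\newcommand{\ii}{\mathrm i}

\title{On the failure of Nekhoroshev stability for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
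The nonlinear part of the periodic KdV Hamiltonian is a concave function of the actions. We prove that the analogue of Nekhoroshev's theorem is nevertheless false. Under analytic Hamiltonian perturbations of size $\ep$ with bounded vector field, solutions starting $\ep$-close to any nonzero finite gap torus can change their actions by order one within time $\ep^{-C\log\log(1/\ep)}$. They can follow any prescribed path of such tori of constant energy.

Conversely, almost every finite gap torus is stable in the energy space for times of this form, up to a triple logarithm in the exponent. The instability comes from a term of order $n^{-3}$ in the KdV frequencies, which the concavity prevents from vanishing.
\end{abstract}

\section{Introduction}

We consider the Korteweg--de Vries (KdV) equation
\[
 \partial_tu=-\partial_x^3u+6u\partial_xu
\]
on the Sobolev spaces $H^s_0$, $s\ge1$, of real functions of mean zero on $\R/\Z$. With respect to the Gardner bracket its Hamiltonian is $\mathcal H(u)=\int_0^1(\frac12u_x^2+u^3)\,dx$. Our subject is the length of time for which its actions stay almost constant when the equation is perturbed.

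Let $\Zc^s$ be the Hilbert space of complex sequences $z=(z_n)_{n\ne0}$ with $\|z\|_s^2=\sum|n|^{2s+1}|z_n|^2<\infty$, and $B_R$ its ball of radius $R$ around $0$. We call $z$ real if $z_{-n}=\bar z_n$. The Birkhoff map $\Phi$ of \cite{KP} is a canonical real analytic diffeomorphism from $H_0^s$ onto the real part of $\Zc^s$. It turns $\mathcal H$ into a function of the actions $I_n=z_nz_{-n}$, $n\ge1$,
\[
 \Hk(I)=\sum_{n\ge1}(2\pi n)^3I_n+H^*(I).
\]
The frequencies are $\om_n=\partial_{I_n}\Hk=(2\pi n)^3+\om_n^*$. We write $\|I\|_{r,1}=\sum n^r|I_n|$, and $|\cdot|$ for the $\ell^1$-norm of a finite vector. For $S\subset\N$ finite, $\xi\in[0,\infty)^S$ is extended by zero, and $\{I=\xi\}$ is called a finite gap torus.

Korotyaev and Kuksin \cite{KK} showed that $H^*$ is concave on $\ell^2_+$. Kappeler, Maspero, Molnar and Topalov \cite{KMMT} showed that it is real analytic there and strictly concave near $0$. These works were motivated by perturbation theory, see \cite{HK}. In finite dimension, strict concavity implies Nekhoroshev's theorem \cite{Ne,Lo}: under analytic perturbations of size $\ep$, all actions vary by at most $\ep^b$ for times $\exp(\ep^{-a})$. Bambusi and G\'erard \cite{BG} proved such a theorem near finite gap tori of the Benjamin--Ono equation, for analytic perturbations with bounded vector field on the energy space.

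We study the same class of perturbations of KdV. For $f$ holomorphic on an open set $U\subset\Zc^s$ and real on real points, put
\[
 \|f\|_U=\sup_U\big(|f|+\|X_f\|_s\big),\qquad
 (X_f)_{\pm n}=\pm\ii\,\partial f/\partial z_{\mp n}.
\]
With $\mathcal F=f\circ\Phi$, the Hamiltonian $\Hk+f$ corresponds to the equation
\begin{equation}\label{pert}
 \partial_tu=-\partial_x^3u+6u\partial_xu+\partial_x\partial_u\mathcal F(u).
\end{equation}
On a small complex neighborhood of a compact subset of $H_0^s$, the maps $\Phi$, $d\Phi$ and $(d\Phi)^{-1}$ are bounded. There $\|f\|_U$ is comparable to the size of $\mathcal F$ and of its vector field in $H^s$. In particular these perturbations are admissible in the KAM theorem for KdV \cite{Ku,KP}.

Our main result says that energy conservation is the only lasting constraint on the actions. Set
\[
 \lf(\rho)=\log\log(1/\rho).
\]

\begin{thm}\label{main}
Let $s\ge1$, $0<\delta<1$, and let $S\subset\N$ be finite. Let $\xi\colon[0,1]\to[0,\infty)^S\setminus\{0\}$ be a Lipschitz path on which $\Hk$ is constant. There is $C_*>0$ with the following property. For any $R>0$, any $0<\rho\le\rho_0(R)$ and any
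\[
 T\ge\rho^{-C_*\lf(\rho)},
\]
there are a real polynomial $f$ in finitely many Birkhoff coordinates and a smooth solution of \eqref{pert} such that
\[
 \|f\|_{B_R}\le T^{-1+\delta},\qquad
 \|I(t)-\xi(t/T)\|_{2s+1,1}\le\rho\quad\forall\,0\le t\le T .
\]
The constants $C_*$ and $\rho_0(R)$ depend on the path only through $S$ and a bound for $|\xi|$, $1/|\xi|$ and its Lipschitz constant.
\end{thm}

\begin{rem}
Since $|\dot I_n|\le C\|f\|_{B_R}$ in $B_R$, a drift of order one under a perturbation of size $\ep$ takes time at least $c/\ep$. Fixing $\rho$ and letting $T\to\infty$, we see that time $\ep^{-1/(1-\delta)}$ suffices, for every $\delta>0$, starting from any fixed neighborhood of the torus $I=\xi(0)$.
\end{rem}

A single perturbation destabilizes a whole family of tori.

\begin{thm}\label{main2}
Let $s,q\ge1$ and let $S\subset\N$ be finite and nonempty. There are a real entire function $f$ on $\Zc^s$, with $\|f\|_{B_R}<\infty$ for all $R$, and a sequence $\ep_i\downarrow0$ with the following property. For every $\xi\in[0,\infty)^S\setminus\{0\}$ there are $c,C>0$ such that, for all large $i$, the Hamiltonian $\Hk+\ep_if$ has a smooth solution with
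\[
 \|I(0)-\xi\|_{2s+1,1}\le\ep_i^{\,q},\qquad
 \sum_{n\in S}|I_n(T)-\xi_n|\ge c
 \quad\text{for some }0<T\le\ep_i^{-C\lf(\ep_i)}.
\]
\end{thm}

So the estimate of \cite{BG} has no counterpart for KdV, whatever the exponents. The double logarithm cannot be removed.

\begin{thm}\label{main3}
Let $s=1$ and let $S\subset\N$ be finite and nonempty. For almost every $\xi\in(0,\infty)^S$ and every complex neighborhood $U\subset\Zc^1$ of the torus $I=\xi$, there are $c,C,\rho_0>0$ such that the following holds. If $0<\rho\le\rho_0$, $\|f\|_U\le\ep\le\rho^2$ and $\|I(0)-\xi\|_{3,1}\le\rho$, then the solution of \eqref{pert} exists and satisfies
\[
 \|I(t)-\xi\|_{3,1}\le C\rho\qquad\text{for }\
 |t|\le\ep^{-1}\rho^{-c\,\lf(\rho)/\log\lf(\rho)}.
\]
\end{thm}

Let $B_R\subset\Zc^1$ contain the torus $I=\xi$, and fix a small $c_0>0$. Let $T_\ep(\xi)$ be the infimum of the times in which $\|I-\xi\|_{3,1}$ can grow from at most $\ep$ to $c_0$ under a perturbation with $\|f\|_{B_R}\le\ep$. Apply Theorem~\ref{main} with $\rho=\ep$ to the path in Section~\ref{s:single}, and Theorem~\ref{main3} with $\rho=\ep^{1/2}$. This gives

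\begin{cor}
For almost every $\xi\in(0,\infty)^S$, as $\ep\to0$,
\[
 \log T_\ep(\xi)=\log(1/\ep)\,\big(\log\log(1/\ep)\big)^{1+o(1)} .
\]
\end{cor}

\begin{rem}
Our perturbations are nonlocal. The construction also uses that the initial distance is measured in the space on which $f$ is analytic, as it is in \cite{BG}. It does not decide the question for local perturbations $\int P(x,u)\,dx$, or for data lying exactly on the given torus.
\end{rem}

\noindent{\em Method of proof:} We show that
\[
 \om_n^*\approx-\frac{D(I)}{(\pi n)^3},\qquad D(I)=H^*(I)-I\cdot\om^*(I).
\]
By concavity, $D(I)>0$ for $I\ne0$. A greedy algorithm then approximates any frequency to accuracy $\eta$ by a sum of $O(\log\log(1/\eta))$ terms $\pm\om_n$. It follows that the near resonances of this order span the whole tangent plane of the energy surface, at every point. Hence the confinement behind Nekhoroshev's theorem is absent. For Benjamin--Ono, by contrast, $\om_n-n^2$ is eventually constant on a finite gap torus.

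To use these resonances one after another, we excite a block of high modes that serves as a clock. The states of the clock at different times are almost orthogonal. This lets us localize polynomial perturbations along the orbit at little cost in the analytic norm. Brouwer's theorem then turns a pseudo-orbit into an exact one. Theorem~\ref{main3} follows from a normal form and a small divisor estimate showing that much shorter sums are nonresonant.

\medskip
\noindent{\em Related works:} Kappeler and Molnar \cite{KM} proved strict concavity of $H^*$ on an open dense set. Huang \cite{Hu} proved it at every finite gap torus. He deduced stability of the actions for times of order $\ep^{-1}$, and conditionally for polynomially longer times, allowing perturbations that lose a derivative. For local perturbations, Kappeler and Montalto \cite{KMo} obtained stability for times $\ep^{-2}$ near nonresonant finite gap tori. Bernier and Gr\'ebert \cite{BeG1} obtained all polynomial times for generic small solutions.

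On the side of instability, the closest work is by Bourgain and Kaloshin \cite{BK}. They showed that long time stability fails for quasi-convex model systems with about $\log(1/\ep)$ degrees of freedom. The use of auxiliary degrees of freedom as a clock goes back to Herman, see \cite{MS}. The deformation in the proof of Proposition~\ref{tail} is an isoperiodic one in the sense of \cite{GS}. The normal form iteration is standard, cf.\ \cite{Ba}, and the induction in Appendix~\ref{a:div} is in the spirit of \cite{BeG2}.

\medskip
\noindent{\em Organization of the paper:} Section~\ref{s:prel} collects known results. Section~\ref{s:freq} treats the frequencies and their resonances. The three theorems are proved in Sections~\ref{s:main}--\ref{s:stab}.

\section{Preliminaries}\label{s:prel}

\begin{thm}[\cite{KK,KMMT,KM}]\label{known}
(i) $H^*$ is analytic on a complex neighborhood of $\ell^2_+$ in $\ell^2$ and concave on $\ell^2_+$. Moreover $H^*(0)=0$, $\om^*(0)=0$ and $d_0\om^*=-6\,\mathrm{Id}$.

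(ii) The $\om_n^*$ are analytic, and $\om_n^*+6I_n=O(n^{-1})$ locally uniformly, on a complex neighborhood of the positive cone of the space with norm $\|\cdot\|_{1/2,1}$.
\end{thm}

Item (ii) is \cite[Theorem 1.2(iii)]{KM}, in the arXiv numbering, for the Sobolev index $-1/4$. For $L>0$ let
\[
 \Kc_L=\{I:\ 0\le I_n\le Ln^{-3}\ \forall n\ge1\}.
\]
This set is compact for $\|\cdot\|_{1,1}$, and the corresponding potentials form a compact subset of $L^2$. So locally uniform estimates are uniform on $\Kc_L$. In particular $\om^*$ and $d\om^*$ are bounded there, and Cauchy's estimate gives
\begin{equation}\label{twist}
 |\partial_{I_k}\om_n+6\delta_{nk}|\le Ck^{1/2}/n\qquad\text{on }\Kc_L.
\end{equation}

By (i), the vector field of $\Hk+f$ is the sum of a skew-adjoint diagonal operator and a locally Lipschitz map on $\Zc^s$. Solutions are understood in the sense of Duhamel's formula. With $z_n=\sqrt{I_n}e^{\ii\theta_n}$, Hamilton's equations read $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$.

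Next we recall some facts from \cite[Sections 2 and 4]{KMMT}. Let $u$ be a real potential whose set $B$ of open gaps is finite. Denote the gaps of $-\partial_x^2+u$ by $G_0=(-\infty,\lm_0^+]$ and $G_k=[\lm_k^-,\lm_k^+]$. Let $\mu_k\in G_k$ be the critical points of the discriminant $\Delta$. The Floquet exponent $F$, with $\Delta=2\cosh F$, is analytic off $G_0\cup\bigcup_{k\in B}G_k$, and
\begin{equation}\label{Fprime}
 F'(\lm)=\frac{\prod_{k\in B}(\mu_k-\lm)}{2\ii\,Y(\lm)},\qquad
 Y^2=(\lm-\lm_0^+)\prod_{k\in B}(\lm_k^+-\lm)(\lm_k^--\lm).
\end{equation}
The function $F_k=F+\ii k\pi$ has opposite boundary values on the two sides of $G_k$. They are real and of constant sign on each side. With $\Gamma_k$ a circuit around $G_k$,
\begin{equation}\label{IR}
 I_k=-\frac1\pi\oint_{\Gamma_k}F_k\,d\lm,\qquad
 H^*=\sum_k r_k,\qquad r_k=8k\oint_{\Gamma_k}F_k^3\,d\lm .
\end{equation}
At infinity $F^4$ has a convergent Laurent expansion
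\begin{equation}\label{F4}
 F^4=\lm^2-\mathcal H_0+O(1/\lm),\qquad
 \mathcal H_0=\tfrac12\int_0^1u^2\,dx=\sum_k2\pi kI_k ,
\end{equation}
where the last equality is Parseval's identity \cite{KP}. Uniformly for actions in $\Kc_L$,
\begin{equation}\label{unif}
 \lm_k^\pm=k^2\pi^2+O(1),\qquad \max_{G_k}F_k^2=O(I_k/k),\qquad r_k=O(I_k^2).
\end{equation}

\section{Asymptotics and resonances of the frequencies}\label{s:freq}

\subsection{The term of order $n^{-3}$}

\begin{prop}\label{tail}
The function $D(I)=H^*(I)-I\cdot\om^*(I)$ is positive on $\ell^2_+\setminus\{0\}$. For $I\in\Kc_L$ and $n\ge1$,
\[
 \Big|\om_n^*(I)+\frac{D(I)}{(\pi n)^3}\Big|\le C_L\,(I_n+n^{-4}).
\]
\end{prop}

\begin{proof}
We have $D(I)=-\int_0^1t\,d^2_{tI}H^*(I,I)\,dt$. By Theorem~\ref{known}(i) the Hessian is nonpositive, and it is negative for small $t$. Hence $D(I)>0$.

For the estimate we may assume that $n$ is large. By continuity we may also assume that the support $B$ of $I$ is finite and contains $n$. Regard $F$ as a function of $\lm$ and of $I\in(0,\infty)^B$. For $k\in B$, the derivative $\partial_{I_k}F$ changes sign across each cut and has at most inverse square root singularities at the endpoints. By \eqref{F4} it is $O(|\lm|^{-3/2})$ at infinity. So it lies in the space of functions $p/Y$ with $p$ a polynomial of degree less than $\#B$. By \eqref{IR} these derivatives form the basis dual to the functionals $-\frac1\pi\oint_{\Gamma_k}$. By \eqref{Fprime}, $\psi=F'/(\lm-\mu_n)$ lies in the same space. Therefore
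\[
 \psi=\sum_{k\in B}V_k\,\partial_{I_k}F,\qquad V_k=-\frac1\pi\oint_{\Gamma_k}\psi\,d\lm .
\]
Differentiate \eqref{F4} and the formula for $H^*$ in the direction $V$. Since $4F^3\psi\to2$ at infinity, we obtain
\begin{equation}\label{two}
 \sum_k2\pi kV_k=-2,\qquad
 \sum_kV_k\om_k^*=24\sum_kk\oint_{\Gamma_k}F_k^2\psi\,d\lm .
\end{equation}
For $k\ne n$, integrate by parts and shrink $\Gamma_k$ to $G_k$. The mean value theorem gives points $x_k,x_k'\in G_k$ with
\[
 V_k=\frac{I_k}{(x_k-\mu_n)^2},\qquad
 24k\oint_{\Gamma_k}F_k^2\psi\,d\lm=\frac{r_k}{(x_k'-\mu_n)^2}.
\]
By \eqref{unif} both denominators are at least $(k^2-n^2)^2$. So the first identity in \eqref{two} yields $V_n=-(\pi n)^{-1}(1+O(n^{-4}))$.

On each side of $G_n$ the function $\psi$ has constant argument. Hence the term $k=n$ on the right of the second identity is at most $24\pi n|V_n|\max_{G_n}F_n^2\le C|V_n|I_n$ in modulus. Thus
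\[
 V_n\big(\om_n^*+O(I_n)\big)=\sum_{k\ne n}\Big(\frac{r_k}{(x_k'-\mu_n)^2}-\frac{I_k\om_k^*}{(x_k-\mu_n)^2}\Big).
\]
The numerators are $O(k^{-3})$. For $k\le n/2$ and $x\in G_k$ we have $(x-\mu_n)^{-2}=(\pi n)^{-4}+O(k^2n^{-6})$. The terms with $k>n/2$ contribute $O(n^{-5})$ to the sum and $O(n^{-2})$ to $D=\sum_k(r_k-I_k\om_k^*)$. So the right side equals $D/(\pi n)^4+O(n^{-5})$. Dividing by $V_n$ finishes the proof.
\end{proof}

\subsection{Short resonances}

In this subsection we assume
\begin{equation}\label{hyp}
 I\in\Kc_L,\qquad D(I)\ge d_0>0,\qquad I_n\le Ln^{-4}\ \text{ for even }n.
\end{equation}
Constants depend only on $L$ and $d_0$. We write $\om=\om(I)$, and $Q$ is a large multiple of $8$. An integer vector $k$ is called \emph{short} if
\begin{equation}\label{short}
 |k|\le C\log\log Q,\qquad \prod_n n^{|k_n|}\le Q^C .
\end{equation}

\begin{lem}\label{greedy}
For every real $x$ with $|x|\le2\om_Q$ there is a short vector $b(x)$, supported in $\{2,4,\dots,Q\}$, with $|b(x)\cdot\om-x|\le CQ^{-3}$.
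\end{lem}

\begin{proof}
Put $P=Q/8$ and $\beta_n=-\om_n^*$. By Proposition~\ref{tail}, for large $n\in12\N$,
\[
 cn^{-3}\le\beta_n\le Cn^{-3},\qquad|\beta_{n-12}-\beta_n|\le Cn^{-4}.
\]
Fix a large $n_0\in12\N$. Write $x=48(2\pi)^3j-r$ with $j\in\Z$ and $0\le r<48(2\pi)^3$. Subtracting $\beta_{n_0}$ from $r$ a bounded number of times leaves a remainder $0\le r_1<\beta_{n_0}$.

Given $r_i>0$, let $n_i>n_0$ be the least multiple of $12$ with $\beta_{n_i}\le r_i$. Then $r_i<\beta_{n_i-12}$, so $n_i\le Cr_i^{-1/3}$. If $n_0$ is large enough,
\[
 0\le r_{i+1}:=r_i-\beta_{n_i}\le Cn_i^{-4}\le Cr_i^{4/3}\le r_i^{5/4}.
\]
Stop when $r_i=0$ or $n_i>P$, and discard that last index. The remainder is then $O(P^{-3})$. If $n_1,\dots,n_p$ are the indices kept, then $r_p\ge cP^{-3}$. Hence $p\le C\log\log P$ and
\[
 \prod n_i\le C^pr_p^{-5/3}\le P^C,\qquad \sum n_i^3\le C/r_p\le CP^3 .
\]
Let $b'$ be the sum of the unit vectors of all modes used, including the copies of $n_0$. Since $48$ divides $12^3$,
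\[
 x-b'\cdot\om=48(2\pi)^3j'+O(P^{-3}),\qquad j'\in\Z,\quad|j'|\le CP^3.
\]
Expanding in base $P$, we write $|j'|$ as a sum of a bounded number of products $a_1a_2a_3$ of integers $0\le a_i\le P$. Now
\[
 \sum_{\nu\in\{0,1\}^3}(-1)^{3-|\nu|}\big(2(P+\nu\cdot a)\big)^3=48\,a_1a_2a_3 .
\]
The modes occurring here are even and lie in $[2P,Q]$, where $\om_n^*=O(P^{-3})$. Adding them to $b'$ with the appropriate signs gives $b(x)$.
\end{proof}

\begin{lem}\label{span}
For each $n<Q$ there is a finite sum
\[
 e_n-\frac{\om_n}{\om_Q}e_Q=\sum_kc_k\,k,\qquad\sum_k|c_k|\le2,
\]
over short vectors $k$ supported in $\{n\}\cup\{2,4,\dots,Q\}$ with $|k\cdot\om|\le CQ^{-3}$.
\end{lem}

\begin{proof}
Only finitely many vectors are candidates for $b(x)$, so we may take $b$ piecewise constant. Note that $|\om_n|\le\om_Q$. For $m\in\{n,Q\}$ and $|x|\le\om_Q$ put
\[
 k_m(x)=b(x+\om_m)-b(x)-e_m .
\]
These vectors have the required properties, after enlarging $C$. The expression $\int_0^{\alpha}(b(x+\alpha')-b(x))\,dx$ is symmetric in $\alpha,\alpha'$. Therefore
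\[
 \om_Qe_n-\om_ne_Q=\int_0^{\om_n}k_Q(x)\,dx-\int_0^{\om_Q}k_n(x)\,dx .
\]
Divide by $\om_Q$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:main}

\subsection{Setup}

In this section $C$ denotes constants depending only on $s$, $S$ and the bounds on the path. A small $\beta>0$ is fixed in terms of these constants and $\delta$. We stress that $C$ does not depend on $\beta$ or $R$. Put
\[
 C_*=2/\beta,\qquad M=\lceil T^\beta\rceil,\qquad K=\lceil10/\beta\rceil+1 .
\]
We take $\rho_0\le1/(R+1)$ so small that $M$ is as large as needed in terms of $\beta$. Since $\log T/\log\log T$ is increasing, the hypothesis on $T$ gives
\begin{equation}\label{rhoM}
 \rho^{-\log\log T}\le M .
\end{equation}
Divide $[0,T]$ into $N=\lfloor TM^{-12s-9}\rfloor$ intervals $\Delta_j=[jT_1,(j+1)T_1]$, $0\le j<N$, with midpoints $t_j$. Thus $M^{12s+9}\le T_1\le2M^{12s+9}$.

Let $Q=8\lceil T_1\rceil^2$. Let $\Cc$, the \emph{clock}, consist of the first $M$ odd integers above $M^6$. The active modes are
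\[
 A=S\cup\Cc\cup\{2,4,\dots,Q\}.
\]
Our $f$ will depend only on these modes. So the subspace on which all other modes vanish is invariant, and we work in it. It consists of finite gap potentials, which are smooth.

Put $a=\rho^4M^{-12s-7}$. For $y\in[a,2a]^{\Cc}$ define $J=J(y)$ by
\[
 J_n=y_n\quad(n\in\Cc),\qquad J_n=\rho^4n^{-2s-3}\quad(n\in A\setminus\Cc).
\]
Then $\|J\|_{2s+1,1}\le C\rho^4$. Fix $L$ with $\xi_n(\tau)\le(L-3)n^{-4}$, and an even $m$ with $\om_m\ge1$ on $\Kc_L$. Define $I(\tau,y)=\xi(\tau)+J+\alpha(\tau,y)e_m$ by the equation
\[
 \Hk(I(\tau,y))=E:=\Hk(\xi(0))+\sum_n(2\pi n)^3J_n+\rho^2 .
\]
Since $H^*(\xi+J)-H^*(\xi)=O(\rho^4)$, it has a unique solution $0<\alpha\le2\rho^2$. The function $\alpha$ is $C$-Lipschitz in $\tau$, and $\partial_{y_k}\alpha=-\om_k^*/\om_m$.

All the points $I(\tau,y)$ satisfy \eqref{hyp} with a fixed $d_0$, because $D$ is continuous and positive on $\Kc_L\setminus\{0\}$. They also satisfy
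\begin{equation}\label{lower}
 I_n(\tau,y)\ge\rho^4n^{-2s-3}\ge M^{-C},\qquad n\in A .
\end{equation}
By \eqref{twist} and Proposition~\ref{tail},
\begin{equation}\label{clocktwist}
 \partial_{y_k}\big[\om_n(I(\tau,y))\big]=-6\delta_{nk}+O(M^{-3}),\qquad n,k\in\Cc .
\end{equation}

Put $I^j=I(j/N,y)$ for $0\le j\le N$, and $\om^j=\om(I^j)$. Then $|I^{j+1}-I^j|\le C/N$. Let $\vartheta\colon[0,T]\to\R^A$ be continuous, with $\vartheta(0)=0$ and $\dot\vartheta=\om^j$ on $\Delta_j$. The $j$th \emph{reference segment} is $\zeta_j(t)=(I^j,\vartheta(t))$, $t\in\Delta_j$. Let $z^j$ be the point $\zeta_j(t_j)$ in Birkhoff coordinates. We may assume that $B_R$ contains all real points with $I_n\le2I^j_n$ for some $j$ and all $n$.

\subsection{The clock}

\begin{lem}\label{clock}
One can choose $y$ so that for all $j$ and all $t\in[0,T]$ with $|t-t_j|\ge T_1/2$,
\[
 \Big|\frac1M\sum_{n\in\Cc}e^{\ii(\vartheta_n(t)-\vartheta_n(t_j))}\Big|\le M^{-1/3}.
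\]
\end{lem}

\begin{proof}
Take $y$ uniformly distributed, and fix $t$ and $j$. The vector
\[
 \Omega(y)=\Big(\frac{\vartheta_n(t)-\vartheta_n(t_j)}{t-t_j}\Big)_{n\in\Cc}
\]
is a convex combination of the vectors $(\om_n^i)_{n\in\Cc}$, with weights independent of $y$. By \eqref{clocktwist}, $d\Omega+6\,\mathrm{Id}$ has norm $O(M^{-2})$ on $\ell^\infty$. So $\Omega$ is injective, its Jacobian is at least $(6-CM^{-2})^M$ in modulus, and its image lies in a cube of side $(6+CM^{-2})a$. Hence the law of $\Omega$ is at most twice the uniform law on that cube.

Under the uniform law, the variables $e^{\ii(t-t_j)\Omega_n}$ are independent. Their means are at most $1/(aT_1)\le1/M$ in modulus. By Hoeffding's inequality, the average in the lemma exceeds $\frac12M^{-1/3}$ with probability at most $C\exp(-cM^{1/3})$.

This average is $CM^{18}$-Lipschitz in $t$. It therefore suffices to control it on an $M^{-20}$-net, for each $j$. That makes at most $CT^2M^{20}$ events, and $T\le M^{1/\beta}$. Their union has probability less than one.
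\end{proof}

Fix such a $y$ and define the polynomials
\[
 \chi_j^\pm(z)=\frac1M\sum_{n\in\Cc}\frac{z_{\pm n}}{z^j_{\pm n}},\qquad
 W_j=(\chi_j^+\chi_j^-)^K .
\]
At real points $W_j=|\chi_j^+|^{2K}$. For $|t-t_j|\le M^{-19}$ we have $W_j(\zeta_j(t))\ge1/2$. Hence
\begin{equation}\label{mass}
 w_j:=\int_{\Delta_j}W_j(\zeta_j(t))\,dt\ge M^{-19}.
\end{equation}
The next lemma shows that the sum of all $N$ of these polynomials costs almost nothing in the analytic norm.

\begin{lem}\label{bessel}
$\sum_j|W_j|\le M$ on the complex ball $B_{R+1}$.
\end{lem}

\begin{proof}
Write $\chi_j^+=\langle x,\mathbf e_j\rangle$, where $x=(z_n/\sqrt{My_n})_{n\in\Cc}$ and $\mathbf e_j=M^{-1/2}(e^{\ii\vartheta_n(t_j)})_{n\in\Cc}$. On $B_{R+1}$ we have $\|x\|^2\le(R+1)^2\rho^{-4}\le\rho^{-6}$.

By Lemma~\ref{clock}, the Gram matrix of the unit vectors $\mathbf e_j^{\otimes K}$ has off-diagonal entries of modulus at most $M^{-K/3}\le1/N$. Its norm is thus at most $2$, and
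\[
 \sum_j|\chi_j^+|^{2K}=\sum_j|\langle x^{\otimes K},\mathbf e_j^{\otimes K}\rangle|^2\le2\rho^{-6K}\le M
\]
by \eqref{rhoM}. The same holds for $\chi_j^-$, and $2|W_j|\le|\chi_j^+|^{2K}+|\chi_j^-|^{2K}$.
\end{proof}

\subsection{The perturbation}

For $k\in\Z^A$ let
\[
 \mathbf m_{j,k}(z)=\prod_{k_n>0}\Big(\frac{z_n}{z_n^j}\Big)^{k_n}\prod_{k_n<0}\Big(\frac{z_{-n}}{z_{-n}^j}\Big)^{|k_n|}.
\]
By \eqref{lower}, $|z_{\pm n}/z^j_{\pm n}|\le n\rho^{-3}$ on $B_{R+1}$. If $k$ is short, then \eqref{short} and \eqref{rhoM} give
\begin{equation}\label{cost}
 |\mathbf m_{j,k}|\le Q^C\rho^{-C\log\log Q}\le M^C\qquad\text{on }B_{R+1}.
\end{equation}
This is the step that requires the double logarithm.

Let $A'=A\setminus\{Q\}$; a prime on a vector means that its $Q$th component is omitted. For $n\in A'$, apply Lemma~\ref{span} at $I^j$ and put
\[
 g_{j,n}=\sum_kc_k\,\frac{\mathbf m_{j,k}-\mathbf m_{j,-k}}{2\ii}.
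\]
On the real torus $I=I^j$ this equals $\sum_kc_k\sin\big(k\cdot(\theta-\vartheta(t_j))\big)$. Along $\zeta_j$ the arguments of the sines are $O(Q^{-3}T_1)=O(T_1^{-5})$. Hence
\begin{equation}\label{gj}
 |g_{j,n}|+|(\partial_\theta g_{j,n})'-e_n|\le CT_1^{-5}\qquad\text{along }\zeta_j .
\end{equation}

Let $M\le\Lambda\le T^{1/4}$. We choose $\Lambda$ below, and the constants $C$ do not depend on it until then. The parameters of the perturbation range over the compact convex set
\[
 \mathcal P=\big\{(v^j,p^j)_{0\le j<N}:\ v^j\in\R^{A'},\ p^j\in\R^A,\ |v^j|\le M/N,\ |p^j|\le\Lambda/N\big\}.
\]
Define
\[
 f=\sum_jf_j,\qquad
 f_j=\frac{W_j}{w_j}\Big(p^j\cdot(I-I^j)-\sum_{n\in A'}v_n^j\,g_{j,n}\Big),\qquad H=\Hk+f .
\]
By \eqref{mass}, \eqref{cost} and Lemma~\ref{bessel}, $|f|\le M^C\Lambda/N$ on $B_{R+1}$. Since $f$ involves only modes up to $Q$, Cauchy's estimate gives
\begin{equation}\label{size}
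 \|f\|_{B_R}\le(1+Q^{2s+1})\sup_{B_{R+1}}|f|\le M^C\Lambda/T .
\end{equation}

\subsection{Construction of the orbit}

Let $\Uc_j$ be the set of real $(I,\theta)$ such that, for some $t\in\Delta_j$ and all $n\in A$,
\[
 |I_n/I_n^j-1|\le1/M,\qquad|\theta_n-\vartheta_n(t)|\le1/M .
\]
It contains an $M^{-C}$-neighborhood of $\zeta_j$. On $\Uc_j$ we have $|\chi_j^\pm|\le1+3/M$. For $i\ne j$, Lemma~\ref{clock} gives $|\chi_i^\pm|\le M^{-1/4}$ there, so $|\chi_i^\pm|^{2K-2}\le T^{-5}$. By \eqref{lower}, each derivative in $(I,\theta)$ costs a factor of at most $M^C$. For small $\beta$ it follows that
\begin{equation}\label{C2}
 \|f_j\|_{C^2(\Uc_j)}\le M^C\Lambda/N,\qquad\|f-f_j\|_{C^2(\Uc_j)}\le T^{-2}.
\end{equation}
In particular $\partial_{I_Q}H\ge1$ on $\Uc_j$.

At the points $(I^j,\vartheta(jT_1))$, $0\le j\le N$, Lemma~\ref{clock} applies to all the $\chi_i^\pm$, so $|f|\le T^{-2}$ there. Hence there is a unique $\sigma_j$ with $|\sigma_j|\le T^{-2}$ such that
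\[
 Z_j=(I^j+\sigma_je_Q,\ \vartheta(jT_1))\qquad\text{satisfies}\qquad H(Z_j)=E .
\]
It depends continuously on the parameters. Let $(I(t),\theta(t))$, $t\in\Delta_j$, be the orbit of $H$ starting from $Z_j$ at time $jT_1$. Denote its endpoint by $(\hat I^j,\hat\theta^j)$.

\begin{lem}\label{step}
This orbit stays within $M^C\Lambda/N$ of $\zeta_j$. There is $C_1\ge1$, independent of $\Lambda$ and $\beta$, such that
\[
 |(\hat I^j-I^{j+1})'-v^j|\le M/N,\qquad
 |\hat\theta^j-\vartheta((j+1)T_1)-p^j|\le M^{C_1}/N .
\]
\end{lem}

\begin{proof}
As long as the orbit is in $\Uc_j$, \eqref{C2} gives
\[
 |\dot I|\le M^C\Lambda/N,\qquad|\dot\theta-\om^j|\le M^C|I-I^j|+M^C\Lambda/N .
\]
Since $T_1\le M^C$, integrating these in turn proves the first claim. In particular the orbit does not leave $\Uc_j$.

Now replace $df$ along the orbit by $df_j$ along $\zeta_j$, and neglect $\sigma_j$. By \eqref{C2} the total error over $\Delta_j$ is at most $M^C\Lambda^2/N^2$, which is at most $1/N$ for small $\beta$.

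Along $\zeta_j$ we have $I=I^j$. So the term of $f_j$ containing $p^j$ contributes nothing to $\partial_\theta f_j$, and it contributes $W_jp^j/w_j$ to $\partial_If_j$. Thus
\[
 -\int_{\Delta_j}\partial_\theta f_j(\zeta_j)\,dt
 =\frac1{w_j}\sum_{n\in A'}v_n^j\int_{\Delta_j}\big(W_j\,\partial_\theta g_{j,n}+g_{j,n}\,\partial_\theta W_j\big)(\zeta_j)\,dt .
\]
Along $\zeta_j$ we also have $W_j\ge0$ and $|\partial_\theta W_j|\le2K$. By \eqref{gj} and \eqref{mass}, the $A'$-components of this vector differ from $v^j$ by at most
\[
 CT_1^{-5}(1+2KT_1M^{19})\,|v^j|\le M/(4N).
\]
Together with $|I^{j+1}-I^j|\le C/N$, this proves the first inequality.

The same computation on subintervals of $\Delta_j$ gives $|I(t)-I^j|\le M^C/N$, with no factor $\Lambda$. Finally, integrate
\[
 \dot\theta-\om^j=\om(I(t))-\om^j+\partial_If .
\]
The term containing $p^j$ yields exactly $p^j$, by the definition of $w_j$. All other terms are at most $M^C/N$.
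\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Lambda=M^{C_1}$, which is at most $T^{1/4}$ for small $\beta$. By Lemma~\ref{step}, the continuous map
\[
 (v^j,p^j)_j\mapsto\Big(v^j-(\hat I^j-I^{j+1})',\ \ p^j-\hat\theta^j+\vartheta((j+1)T_1)\Big)_j
\]
sends $\mathcal P$ into itself. By Brouwer's theorem it has a fixed point.

For these parameters, $(\hat I^j,\hat\theta^j)$ and $Z_{j+1}$ agree in every coordinate except possibly $I_Q$. Both points lie in $\Uc_j$ and have energy $E$, and $\partial_{I_Q}H\ge1$ on the segment joining them. So they coincide, and the $N$ pieces form one orbit of $H$. Along it,
\[
 \|I(t)-\xi(t/T)\|_{2s+1,1}\le C\rho^4+C\rho^2+M^C/N\le\rho .
\]
By \eqref{size}, $\|f\|_{B_R}\le M^C/T\le T^{-1+\delta}$ for small $\beta$.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{s:single}

We use two features of the construction above.
\begin{itemize}
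\item[(a)] The polynomial $f$ vanishes to second order where its clock modes vanish.
\item[(b)] Along the orbit, every odd mode outside the clock and the support of the path vanishes.
\end{itemize}
Clocks with different values of $M$ are disjoint.

Let $\Xi_\nu=\{\xi\in[0,\infty)^S:1/\nu\le|\xi|\le\nu\}$ for $\nu\in\N$. Choose $L$ with $2\Xi_\nu\subset\Kc_L$, and an even $m\notin S$ with $\om_m\ge1$ on $\Kc_L$. Given $\xi\in\Xi_\nu$, choose the sign so that $\pm\xi\cdot\om(\xi)\le0$. By concavity, $\Hk((1\pm c_\nu\tau)\xi)\le\Hk(\xi)$ for $0\le\tau\le1$. If $c_\nu>0$ is small, there is therefore a unique small $\alpha(\tau)\ge0$ such that $\Hk$ is constant on the path
\[
 \tau\mapsto(1\pm c_\nu\tau)\xi+\alpha(\tau)e_m .
\]
This path starts at $\xi$ and changes the actions in $S$ by at least $c_\nu/\nu$. Theorem~\ref{main} applies to it with $\delta=1/2$ and with constants depending only on $\nu$.

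Choose $\ep_i\downarrow0$ sufficiently fast, and put $\rho_i=\ep_i^q/2$. For each $\nu\le i$ take a $\rho_i$-net of $\Xi_\nu$ for $\|\cdot\|_{2s+1,1}$. Together these nets have at most $\rho_i^{-\#S-1}$ points. For each point apply Theorem~\ref{main} with $R=i$, $\rho=\rho_i$ and
\[
 \rho_i^{-C_*\lf(\rho_i)}\le T\le\rho_i^{-2C_*\lf(\rho_i)} .
\]
As $T$ runs through this range, $M$ takes every integer value between $\rho_i^{-2\lf(\rho_i)}$ and $\rho_i^{-4\lf(\rho_i)}$. So we can arrange that all the clocks, for all points and all $i$, are disjoint from each other and from $S$.

Let $f^{(i)}$ be the sum of the polynomials obtained at stage $i$. Then
\[
 \|f^{(i)}\|_{B_i}\le\rho_i^{-\#S-1+\lf(\rho_i)}\le2^{-i}\ep_i .
\]
Hence $f=\sum_if^{(i)}/\ep_i$ is entire, with $\|f\|_{B_R}<\infty$ for all $R$.

Consider one of the orbits from stage $i$. By (a) and (b), the vector fields of all the other polynomials vanish along it. It is therefore an orbit of $\Hk+\ep_if$. Given $\xi\in\Xi_\nu$ and a large $i$, the orbit attached to the nearest point of the net has the required properties. \qed

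\section{Proof of Theorem~\ref{main3}}\label{s:stab}

Let $\xi$ satisfy the conclusion of Lemma~\ref{div} in Appendix~\ref{a:div}. Put
\[
 r=\rho^{1/4},\qquad\gamma=r^{1/2},\qquad
 K=\lfloor c_1\lf(\rho)/\log\lf(\rho)\rfloor,\qquad K'=\log^2(1/\rho).
\]
Let $k\in\Z^S$ and let $l$ be an integer vector supported outside $S$. For small $c_1$ and $\rho$ we claim
\begin{equation}\label{nonres}
 |k|\le K',\ \ |l|\le K,\ \ |(k+l)\cdot\om(\xi)|<\gamma
 \quad\Longrightarrow\quad k=0,\ \ \sum_nl_nn^3=0 .
\end{equation}
Indeed, put $j=\sum_n(k_n+l_n)n^3$. The hypothesis forces $|j|\le CK'$. If $(k,j)\ne0$, then Lemma~\ref{div} bounds the divisor below by $\exp(-e^{CK\log K}\,\lf(\rho))$, which exceeds $\gamma$.

\subsection{Normal form}

Use the coordinates $(\theta,y,w)$, where $z_{\pm n}=\sqrt{\xi_n+y_n}\,e^{\pm\ii\theta_n}$ for $n\in S$ and $w=(z_n)_{|n|\notin S}$. For a fixed small $\sigma>0$ and $0<a\le1$, the complex domains
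\[
 \Dc_a=\{|\mathrm{Im}\,\theta|<a\sigma,\ |y|<ar,\ \|w\|_1<ar\}
\]
lie in $U$. Measure tangent vectors by $\max(|\theta|/\sigma,|y|/r,\|w\|_1/r)$. Let $[g]_a$ be the supremum over $\Dc_a$ of this norm of $X_g$. We write $\{g,g'\}=dg(X_{g'})$.

Up to a constant, $H=\Hk+f=H_0+H_2+f$, where $H_0=\om(\xi)\cdot(I-\xi)$. By Theorem~\ref{known}(i) and the hypothesis on $f$,
\[
 [H_2]_1\le Cr,\qquad[f]_1\le C\ep/r\le Cr .
\]
The flow $\phi^t$ of $H_0$ preserves the domains and the norms.

Fix an even real $\psi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $\Pi$ and $\mathcal S$ be the operators $g\mapsto\int\kappa(t)\,g\circ\phi^t\,dt$ that multiply a function of frequency $\Omega$ by $\psi(\Omega/\gamma)$ and by $(1-\psi(\Omega/\gamma))/(\ii\Omega)$, respectively. Their kernels are real, with $L^1$-norms at most $C$ and $C/\gamma$. Hence
\[
 [\Pi g]_a\le C[g]_a,\qquad[\mathcal Sg]_a\le C\gamma^{-1}[g]_a,\qquad\{H_0,\mathcal Sg\}=\Pi g-g .
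\]

Suppose the Hamiltonian has the form $H_0+H_2+Z+g$ on $\Dc_a$, with $[Z]_a+[g]_a\le C\ep/r$. Let $\Psi^t$ be the flow of $\mathcal Sg$. Composing with $\Psi^1$ gives the same form, with $Z_+=Z+\Pi g$ and
\[
 g_+=(H_2+Z+g)\circ\Psi^1-(H_2+Z+g)
 +\int_0^1\big((\Pi g-g)\circ\Psi^t-(\Pi g-g)\big)\,dt .
\]
Cauchy's estimate for the commutator of two vector fields yields
\[
 [g_+]_{a-1/(2K)}\le CK\,r\,\gamma^{-1}[g]_a\le r^{1/3}[g]_a .
\]
Start with $Z=0$ and $g=f$, and iterate $K$ times. We obtain a real canonical map $\Psi$ on $\Dc_{1/2}$, whose image contains $\Dc_{1/4}$, with
\[
 H\circ\Psi=H_0+H_2+Z+g,\qquad[Z]_{1/2}\le C\ep/r,\qquad[g]_{1/2}\le C\ep r^{K/3-1}.
\]
The map $\Psi$ moves $y$ and $w$ by at most $C\ep/\gamma\le\rho$. Every monomial of $Z$ has frequency less than $\gamma$ in modulus.

\subsection{Almost conserved quantities}

Let $\Ac=\sum_{n\notin S}(2\pi n)^3I_n$, and let $Y$ be $\Ac$ or one of the $y_n$. Then $Y$ commutes with $H_0+H_2$. The function $\{Y,Z\}$ is holomorphic and bounded by $C\ep$ on $\Dc_{1/2}$. By \eqref{nonres}, its Fourier--Taylor expansion has no term of order at most $K'$ in $\theta$ and of degree at most $K$ in $w$. So at real points with $|y|\le C\rho$ and $\|w\|_1\le Cr^2$,
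\begin{equation}\label{drift}
 |\{Y,H\circ\Psi\}|\le C\ep\big((Cr)^K+e^{-\sigma K'/4}+r^{K/3}\big)\le\ep r^{K/4}.
\end{equation}

This bound controls the derivative of $Y\circ\Psi^{-1}$ along solutions in $\Zc^1$, for the following reason. Such a solution is $C^1$ with values in $\Zc^{-2}$. Hence $\frac d{dt}G=-dH(X_G)$ for every analytic $G$ whose vector field is analytic with values in $\Zc^1$. This applies to $\Hk-\Ac+f$, and together with Duhamel's formula for $\Ac$ it shows that $H$ is conserved. It also applies to $y_n\circ\Psi^{-1}$ and to $H-\Ac\circ\Psi^{-1}=(H\circ\Psi-\Ac)\circ\Psi^{-1}$.

Initially $|y|+\Ac\le C\rho$, before and after the change of variables. As long as this quantity is at most a larger multiple of $\rho$, we have $\|w\|_1\le Cr^2$, and \eqref{drift} applies. Each $Y\circ\Psi^{-1}$ then changes by at most $\rho$ for
\[
 |t|\le\ep^{-1}\rho\,r^{-K/4}=\ep^{-1}\rho^{1-K/16}.
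\]
By continuity, the solution exists and satisfies $|y|+\Ac\le C\rho$ on this whole interval. This proves Theorem~\ref{main3}. \qed

\appendix
\section{Small divisors}\label{a:div}

We use the following Remez inequality, see \cite{Br}. Let $\Bc\subset\R^d$ be a closed cube and $V$ a complex neighborhood of it. Suppose $\varphi$ is holomorphic on $V$ and $0<\sup_V|\varphi|\le e^\nu\sup_\Bc|\varphi|$ with $\nu\ge1$. Then
\begin{equation}\label{remez}
 \mathrm{meas}\{x\in\Bc:|\varphi(x)|\le\eta\sup_\Bc|\varphi|\}\le C\eta^{1/(C\nu)},
\end{equation}
with $C$ depending only on $\Bc$ and $V$. It follows from Cartan's lemma, applied on the segments issuing from a point where $|\varphi|$ attains its maximum over $\Bc$.

\begin{lem}\label{div}
For almost every $\xi\in(0,\infty)^S$ there are $\kappa,C_2>0$ such that
\[
 |(2\pi)^3j+(k+l)\cdot\om^*(\xi)|\ge\Big(\frac{|k|+|j|}{\kappa}\Big)^{-a_{|l|}},\qquad
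 a_p=C_2^{\,p+1}\big((p+1)!\big)^2,
\]
for all $(k,j)\in(\Z^S\times\Z)\setminus\{0\}$ and all integer vectors $l$ of finite support disjoint from $S$.
\end{lem}

\begin{proof}
Let $d=\#S$ and $\Bc=[0,b]^S$, with $b\ge1$ arbitrary. Denote by $\varphi(\xi)$ the expression inside the modulus, and put $p=|l|$ and $h=|k|+|j|$. By Theorem~\ref{known}(i), $|\varphi|\le C(p+1)h$ on a fixed complex neighborhood of $\Bc$, and
\[
 \varphi(0)=(2\pi)^3j,\qquad\nabla\varphi(0)=-6k .
\]
Taylor's formula along a coordinate axis, with step $c/(p+1)$, gives $\sup_\Bc|\varphi|\ge ch/(p+1)$. So \eqref{remez} applies with $\nu\le C\log(p+2)$, and
\[
 \mathrm{meas}\{\xi\in\Bc:|\varphi|<\eta\}\le C\eta^{1/(C(p+1))},\qquad0<\eta<1 .
\]

Let $\kappa$ be small, $x=h/\kappa$ and $a_{-1}=1$. For each $(k,j)$ and $p\ge0$, consider the vectors $l$ with $|l|=p$ supported in $\{n\le x^{a_{p-1}}\}$. There are at most $x^{2pa_{p-1}}$ of them. Remove from $\Bc$ the sets $\{|\varphi|<x^{-a_p}\}$ for these $l$. Since $a_p=C_2(p+1)^2a_{p-1}$, their total measure is at most $Cx^{-(d+2)(p+1)}$ if $C_2$ is large. Summing over $p$ and $(k,j)$, we have removed measure at most $C\kappa^{d+2}$.

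On the remaining set the inequality holds for all $l$, by induction on $p$. Indeed, if $l$ is not among the vectors considered, then $l=\tilde l\pm e_n$ with $|\tilde l|=p-1$ and $n>x^{a_{p-1}}$. By Proposition~\ref{tail}, $|\om_n^*|\le Cn^{-3}\le\frac12x^{-a_{p-1}}$. Hence $|\varphi|\ge\frac12x^{-a_{p-1}}\ge x^{-a_p}$. Now let $\kappa\to0$, and then $b\to\infty$.
\end{proof}

\small
\begin{thebibliography}{99}
\bibitem{Ba} Bambusi, D.: \emph{Nekhoroshev theorem for small amplitude solutions in nonlinear Schr\"odinger equations}. Math. Z. \textbf{230}, 1999.
\bibitem{BG} Bambusi, D., G\'erard, P.: \emph{A Nekhoroshev theorem for some perturbations of the Benjamin--Ono equation with initial data close to finite gap tori}. arXiv:2312.02833.
\bibitem{BeG1} Bernier, J., Gr\'ebert, B.: \emph{Long time dynamics for generalized Korteweg--de Vries and Benjamin--Ono equations}. Arch. Ration. Mech. Anal. \textbf{241}, 2021.
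\bibitem{BeG2} Bernier, J., Gr\'ebert, B.: \emph{Birkhoff normal forms for Hamiltonian PDEs in their energy space}. J. \'Ec. polytech. Math. \textbf{9}, 2022.
\bibitem{BK} Bourgain, J., Kaloshin, V.: \emph{On diffusion in high-dimensional Hamiltonian systems}. J. Funct. Anal. \textbf{229}, 2005.
\bibitem{Br} Brudnyi, A.: \emph{On local behavior of analytic functions}. J. Funct. Anal. \textbf{169}, 1999.
\bibitem{GS} Grinevich, P.G., Schmidt, M.U.: \emph{Period preserving nonisospectral flows and the moduli space of periodic solutions of soliton equations}. Physica D \textbf{87}, 1995.
\bibitem{Hu} Huang, G.: \emph{Long-time stability of KdV actions near finite-gap tori under Hamiltonian perturbations}. arXiv:2610.34601.
\bibitem{HK} Huang, G., Kuksin, S.B.: \emph{The KdV equation under periodic boundary conditions and its perturbations}. Nonlinearity \textbf{27}, 2014.
\bibitem{KMMT} Kappeler, T., Maspero, A., Molnar, J.C., Topalov, P.: \emph{On the convexity of the KdV Hamiltonian}. Comm. Math. Phys. \textbf{346}, 2016; arXiv:1502.05857.
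\bibitem{KM} Kappeler, T., Molnar, J.C.: \emph{On the wellposedness of the KdV/KdV2 equations and their frequency maps}. Ann. Inst. H. Poincar\'e C \textbf{35}, 2018; arXiv:1605.06690.
\bibitem{KMo} Kappeler, T., Montalto, R.: \emph{On the stability of periodic multi-solitons of the KdV equation}. Comm. Math. Phys. \textbf{385}, 2021.
\bibitem{KP} Kappeler, T., P\"oschel, J.: \emph{KdV \& KAM}. Springer, 2003.
\bibitem{KK} Korotyaev, E., Kuksin, S.B.: \emph{KdV Hamiltonian as function of actions}. arXiv:1110.4475.
\bibitem{Ku} Kuksin, S.B.: \emph{Analysis of Hamiltonian PDEs}. Oxford University Press, 2000.
\bibitem{Lo} Lochak, P.: \emph{Canonical perturbation theory via simultaneous approximation}. Russian Math. Surveys \textbf{47}, 1992.
\bibitem{MS} Marco, J.-P., Sauzin, D.: \emph{Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems}. Publ. Math. IH\'ES \textbf{96}, 2002.
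\bibitem{Ne} Nekhoroshev, N.N.: \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}. Russian Math. Surveys \textbf{32}, 1977.
\end{thebibliography}

\end{document}
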